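\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hb}{{\mathbb H}}
\newcommand{\Sb}{{\mathbb S}}
\newcommand{\Zt}{\widetilde Z}
\newcommand{\Vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\title{The Total $Q$-Curvature and the Weyl Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{intro}
The functional $\int |W|^2$, where $W$ is the Weyl tensor, owes its place in
four-dimensional geometry to three properties. It is conformally invariant,
it is bounded below, and its Euler--Lagrange equation is elliptic modulo
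diffeomorphisms and conformal changes. In even dimensions $n\geq 6$ there
are two standard replacements, and each keeps two of the three. The Weyl
energy $\int |W|^{n/2}$ is invariant and nonnegative, but its second
variation at a conformally flat metric is zero. The integral of Branson's
$Q$-curvature (\cite{B}) is invariant, and by \cite{GH} its gradient is a
multiple of the obstruction tensor of \cite{FG}, which has the required
ellipticity. But it has no evident sign. One may ask whether these two
functionals can be combined, or whether some other curvature integral has
all three properties. In this paper we show that the answer is no, on every
closed manifold of every even dimension $n\geq 6$.

When $n=4$, the Chern--Gauss--Bonnet formula reads
$\int Q=8\pi^2\chi(M)-\frac14\int|W|^2$. To obtain a functional bounded
below by combining $-\int Q$ with the Weyl energy in higher dimensions, one
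would need only an inequality
\begin{equation}\label{hope}
\int_M Q\,dv\leq C_1+C_2\int_M|W|^{n/2}\,dv,
\end{equation}
with constants depending on $M$. Several results point in this direction.
By the theorem of Alexakis (\cite{Al}), $\int Q$ differs from a multiple of
$\chi(M)$ by the integral of a pointwise conformal invariant. M\o ller and
\O rsted (\cite{MO}) showed that $\int Q$ has a local maximum at the round
sphere, and Matsumoto (\cite{Ma}) extended this to Einstein metrics of
nonnegative scalar curvature satisfying a spectral condition. Moreover, the
analogue of \eqref{hope} holds for four-dimensional submanifolds of
Euclidean space: the generalized Willmore energy is unbounded below, but it
becomes nonnegative on adding a multiple of the integral of the fourth power
of the trace-free second fundamental form (\cite{Gu}, \S 6.4 of \cite{GR}).
See \cite{LMR} for the variational theory which has grown from this. As far
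as we know, \eqref{hope} has until now been neither proved nor disproved.

We show that it fails, and that no other function of the Weyl energy can be
put on its right hand side:

\begin{theorem}\label{main}
Let $M$ be a closed manifold of even dimension $n\geq 6$. There is a set
$\cG$ of smooth Riemannian metrics on $M$ with the following properties.
\begin{enumerate}
\item $\int_M Q\,dv$ takes every real value on $\cG$.
\item $\int_M|W|^{n/2}\,dv$ is bounded on $\cG$. More generally,
$\int_M|\cT|^p\,dv$ is bounded on $\cG$ whenever $p>2$ and $\cT$ is a
natural tensor which vanishes for all locally conformally flat metrics.
\end{enumerate}
\end{theorem}
\noindent
Here a natural tensor is a linear combination of contractions of tensor
products of the metric, its inverse, and covariant derivatives of order
$\geq 0$ of the curvature tensor.

Large negative values of $\int Q$ can be produced by small, rapidly
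oscillating perturbations. The point is to produce large positive values.
This cannot be done to second order by perturbing a domain in the round
sphere, where the second variation is nonpositive. We find the opposite sign
on the conformally flat products $Z\times\Sb^{n-5}$, where $Z$ is a
hyperbolic 5-manifold whose Laplacian has spectrum in $(0,4)$. The problem
is then to fit an arbitrarily large amount of this geometry into the given
manifold $M$ at a bounded cost in Weyl energy. For this we use the cusped
hyperbolic 5-manifolds fibering over the circle which were discovered by
Italiano, Martelli and Migliorini (\cite{IMM}). Their infinite cyclic covers
contain regions of arbitrarily large volume and fixed topology.

The same metrics rule out every other candidate. By a conformally invariant
integral we mean a functional $\cI(g)=\int I(g)\,dv_g$, with $I$ a natural
scalar, which is constant on each conformal class of each closed
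$n$-manifold. We call $\cI$ nondegenerate if its second variation at the
Euclidean metric is not identically zero. As Lemma~\ref{symbol} shows, this
holds exactly when the Euler--Lagrange equation, linearized there, is
elliptic modulo diffeomorphisms and conformal changes.

\begin{theorem}\label{general}
Let $M$ and $\cG$ be as in Theorem~\ref{main}, and let $\cI$ be a
conformally invariant integral.
\begin{enumerate}
\item If $\cI$ is nondegenerate, it takes every real value on $\cG$. In
particular, $\cI+\Phi\big(\int_M|W|^{n/2}dv\big)$ is unbounded above and
below for every continuous function $\Phi:\R\rightarrow\R$.
\item If $\cI$ is bounded above or below on the metrics of $M$, then its
second and third variations at the Euclidean metric vanish. If in addition
$n=6$, then $\cI$ is independent of the metric.
\end{enumerate}
\end{theorem}

In \S 2 we compute the second variation of a conformally invariant integral
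on $Z\times \Sb^{n-5}$. The set $\cG$ is constructed in \S 3, where
Theorem~\ref{main} is proved, and Theorem~\ref{general} is deduced in \S 4.

\section{The Second Variation}\label{second}
Throughout, $n=2m\geq 6$ and Laplacians are nonnegative. We write $\delta$
for the Euclidean metric and $\Delta_0$ for its Laplacian.

Let $\cI=\int I\,dv$ be a conformally invariant integral. Since it is
invariant under constant rescalings, we may discard the terms of $I$ of the
wrong homogeneity and assume that $I(c^2g)=c^{-n}I(g)$. Integration by parts
gives a natural symmetric 2-tensor $E$ such that
$$
\int \partial_\ep\big(I(g+\ep h)\,dv_{g+\ep h}\big)\big|_{\ep=0}
=\int\langle E(g),h\rangle\,dv_g
$$
for all compactly supported $h$. The invariance of $\cI$ under
diffeomorphisms and conformal changes implies that $E$ is divergence-free
and that $E(\Omega^2g)=\Omega^{2-n}E(g)$. These identities hold on any
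manifold, since every germ of a metric occurs on a closed one. In particular
$E$ vanishes for locally conformally flat metrics. The linearization $E'_g$
of $E$ at $g$ satisfies
\begin{equation}\label{covariance}
E'_{\Omega^2g}(\Omega^2h)=\Omega^{2-n}E'_g(h).
\end{equation}

The following lemma is well known. It is the local counterpart of the
uniqueness of Hessians on the sphere proved in \cite{MO}, and it also
follows from Theorem 1.2 of \cite{GH}. For $0\neq\xi\in\R^n$, let $\Pi(\xi)$
be the orthogonal projection of the symmetric 2-tensors onto those which are
trace-free and annihilate $\xi$.

\begin{lemma}\label{symbol}
There is a constant $a=a(\cI)$ such that $E'_\delta$ is the constant
coefficient operator with symbol $a|\xi|^n\Pi(\xi)$. For $\cI=\int Q\,dv$
one has $a=-1/4$.
\end{lemma}
\begin{proof}
By naturality and homogeneity, $E'_\delta$ has constant coefficients and its
symbol is $O(n)$-equivariant and homogeneous of degree $n$. Since
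$E(\delta)=0$, the operator $E'_\delta$ represents the second variation of
$\cI$, so its symbol is symmetric. Since $E$ vanishes for conformally flat
metrics, $E'_\delta$ annihilates $f\delta$ and $\cL_X\delta$ for all
functions $f$ and vector fields $X$. Thus the symbol vanishes on the kernel
of $\Pi(\xi)$ and preserves its range. The stabilizer $O(n-1)$ of $\xi$ acts
irreducibly on this range, so the symbol is a scalar there.

For $\int Q\,dv$, Theorems 1.1 and 2.1 of \cite{GH} state that
$E=(-1)^m\frac{n-2}2\cO$, where the obstruction tensor $\cO$ is given in
terms of the Schouten tensor $P$ by
$$
\cO_{ij}=(\nabla^l\nabla_l)^{m-2}
\big(\nabla^k\nabla_kP_{ij}-\nabla_i\nabla_jP_k{}^k\big)
$$
modulo terms at least quadratic in curvature. If $h$ is trace-free and
divergence-free on $\R^n$, the variation of $P$ in the direction $h$ is
$\frac1{2(n-2)}\Delta_0h$. Hence $E'_\delta h=-\frac14\Delta_0^mh$.
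\end{proof}

Thus $\cI$ is nondegenerate if and only if $a(\cI)\neq0$. Let $L_g$ be $-4$
times the operator $E'_g$ belonging to $\int Q\,dv$, so that $L_\delta$ has
symbol $|\xi|^n\Pi(\xi)$, and put
$$
B_g(h)=\int\langle L_gh,h\rangle\,dv_g .
$$
By Lemma~\ref{symbol} and \eqref{covariance}, we have $E'_g=a(\cI)L_g$ for
every $\cI$ and every locally conformally flat $g$. For such $g$ and
compactly supported $h$, it follows that
\begin{equation}\label{taylor}
\int\big(I(g+\ep h)\,dv_{g+\ep h}-I(g)\,dv_g\big)
=\tfrac12a(\cI)B_g(h)\,\ep^2+O(\ep^3).
\end{equation}

Now let $(Z,g_Z)$ be a 5-manifold of constant curvature $-1$, with Laplacian
$\Delta$, and let $g_S$ be the metric of the unit sphere $\Sb^{n-5}$, which
is a circle if $n=6$. The product metric $g_0=g_Z+g_S$ is locally
conformally flat. Indeed, if $Z=\Hb^5$ is the upper half space, with
$g_Z=r^{-2}(|dx|^2+dr^2)$ for $x\in\R^4$ and $r>0$, then
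\begin{equation}\label{flat}
g_0=r^{-2}\big(|dx|^2+|dy|^2\big)=r^{-2}\delta,\qquad
y\in\R^{n-4}\setminus\{0\},\quad r=|y|.
\end{equation}

\begin{theorem}\label{formula}
If $f\in C_c^\infty(Z)$, then
$$
B_{g_0}(fg_Z)=\frac{4(n-5)}{n-1}\Vol(\Sb^{n-5})\int_Zf\,q(\Delta)f\,dv,
$$
where
\begin{equation}\label{q}
q(\la)=(\la+5)\prod_{j=1}^{m-1}\big(\la+4j(j-2)\big).
\end{equation}
The polynomial $q$ is negative on $(0,4)$ and positive on $(4,\infty)$.
\end{theorem}
\begin{proof}
The factors with $j=1,2$ in \eqref{q} are $\la-4$ and $\la$, and the others
are positive for $\la\geq0$. This gives the last statement.

By rotation invariance, the function $\langle L_{g_0}(fg_Z),g_Z\rangle$ is
constant along $\Sb^{n-5}$. It depends on $f$ through a differential
operator which, in any hyperbolic chart, is one fixed operator on $\Hb^5$
commuting with all isometries. Such an operator is a polynomial in $\Delta$
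(see Chapter II of \cite{H}). We identify the polynomial by taking $f=r^s$
with $s>0$. Setting $s'=4-s$, we have $\Delta r^s=\la r^s$ with $\la=ss'$.
By \eqref{covariance} and \eqref{flat},
\begin{equation}\label{reduce}
\langle L_{g_0}(r^sg_Z),g_Z\rangle_{g_0}
=r^n\big\langle L_\delta k,\,|dx|^2+dr^2\big\rangle_\delta,\qquad
k=r^s(|dx|^2+dr^2).
\end{equation}
The vector field $X=r^{s+1}\partial_r$ satisfies
$\cL_X\delta=2r^s\big(s\,dr^2-|dx|^2+\delta\big)$. As $L_\delta$ annihilates
$\cL_X\delta$ and $r^s\delta$, we obtain
\begin{equation}\label{gauge}
L_\delta k=\frac{s+1}{s}\,L_\delta\big(r^s|dx|^2\big).
\end{equation}

If $\xi=(0,\eta)$ with $\eta\in\R^{n-4}$, the tensor $|dx|^2$ annihilates
$\xi$ and has trace 4, so
$$
\Pi(\xi)|dx|^2=|dx|^2-\frac4{n-1}
\Big(\delta-\frac{\eta\otimes\eta}{|\eta|^2}\Big).
$$
Hence for any function $u$ of $y$ alone, with $\varphi=\Delta_0^{m-1}u$,
$$
L_\delta\big(u|dx|^2\big)=(\Delta_0\varphi)|dx|^2
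-\frac4{n-1}\big((\Delta_0\varphi)\delta+\nabla^2\varphi\big).
$$
If $u$ is radial, this gives
\begin{equation}\label{radial}
\big\langle L_\delta\big(u|dx|^2\big),\,|dx|^2+dr^2\big\rangle_\delta
=\frac4{n-1}\big((n-6)\Delta_0\varphi-\partial_r^2\varphi\big).
\end{equation}
On $\R^{n-4}$ one has $\Delta_0r^\alpha=-\alpha(\alpha+n-6)r^{\alpha-2}$.
For $u=r^s$ it follows that
$$
\varphi=\prod_{j=0}^{m-2}(s-2j)\prod_{j=1}^{m-1}(s'-2j)\;r^\alpha,\qquad
\alpha=s-2(m-1),
$$
and for this value of $\alpha$,
\[
\begin{split}
(n-6)\Delta_0r^\alpha-\partial_r^2r^\alpha
&=-\alpha\big((n-6)(s-4)+s-n+1\big)r^{s-n}\\
&=(n-5)\,\alpha\,(s'+1)\,r^{s-n}.
\end{split}
\]
Combining these formulae with \eqref{reduce}--\eqref{radial} yields
$$
\langle L_{g_0}(r^sg_Z),g_Z\rangle
=\frac{4(n-5)}{n-1}(s+1)(s'+1)\prod_{j=1}^{m-1}(s-2j)(s'-2j)\;r^s.
$$
Finally, $(s+1)(s'+1)=\la+5$ and $(s-2j)(s'-2j)=\la+4j(j-2)$.
\end{proof}

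Theorem~\ref{formula} already shows a difference from dimension 4. There are
closed hyperbolic 5-manifolds with positive first Betti number (\cite{Mi}),
and these have cyclic covers $Z$ with arbitrarily small first eigenvalue.
The conformally flat metric on $Z\times\Sb^{n-5}$ is then a saddle point of
every nondegenerate $\cI$.

We shall also need to know that the unperturbed product contributes nothing
to $\cI$.

\begin{lemma}\label{zero}
The integrand $I$ of a conformally invariant integral satisfies $I(g_0)=0$.
\end{lemma}
\begin{proof}
By a theorem of Branson, Gilkey and Pohjanpelto (\cite{BGP}), which is also
a special case of \cite{Al}, on locally conformally flat manifolds $I$ is
the sum of a constant multiple of the Pfaffian and the divergence of a
natural vector field. The Pfaffian vanishes on a product of odd-dimensional
manifolds. Each term of a natural vector field contains a derivative of
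curvature, and the curvature of $g_0$ is parallel.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{construction}
We use three facts from topology. By \cite{IMM}, there is a complete
noncompact hyperbolic 5-manifold of finite volume whose compact core,
obtained by cutting off the cusps, fibers smoothly over the circle. By
\cite{LR}, every hyperbolic manifold of finite volume has a finite cover
which is spin. And by \cite{CS}, \cite{R}, every closed spin 4-manifold of
signature zero embeds smoothly in $\R^6$.

A finite cover of a fibered manifold is again fibered. So we may fix a
connected, spin, cusped hyperbolic 5-manifold $Z$ of finite volume whose
core fibers over the circle with connected fiber $F$. The compact
4-manifold $F$ is spin. Its double $DF$ bounds $F\times[0,1]$, so it is spin
of signature zero and embeds in $\R^6$. The normal bundle is trivial, since
its Euler class vanishes. Regarding $DF$ as a submanifold of $\R^n$ and
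taking the boundary of a tubular neighborhood, we see that
$$
\Sigma=DF\times\Sb^{n-5}
$$
embeds as a two-sided hypersurface in $\R^n$, and hence in $M$.

Let $\Zt$ be the infinite cyclic cover of $Z$ defined by the fibration, and
$\tau$ its generating deck transformation. The union of the cusps of $Z$ is
$Y\times[0,\infty)$, with
$$
g_Z=e^{-2\rho}g_Y+d\rho^2,
$$
where $(Y,g_Y)$ is a closed flat 4-manifold, possibly disconnected. Harmonic
1-forms on $Y$ are parallel. So the class of the fibration is represented by
a closed 1-form on $Z$ which in the cusps is pulled back from a parallel
form on $Y$. This parallel form is nowhere zero, because each component of
$Y$ fibers. Let $t$ be a primitive on $\Zt$. Then $t\circ\tau=t+1$, and in
the cusps $t$ is independent of $\rho$ and affine in flat coordinates on
$Y$.

\begin{lemma}\label{test}
There are $f_+,f_-\in C_c^\infty(\Zt)$ such that
$B_{g_0}(f_\pm g_Z)=\pm2$ on $\Zt\times\Sb^{n-5}$.
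\end{lemma}
\begin{proof}
We first show that $0$ is in the $L^2$ spectrum of $\Delta$ on $\Zt$, by the
usual argument for amenable covers (compare \cite{Br}). In the cusps
$|dt|^2=O(e^{2\rho})$ and $dv=e^{-4\rho}d\rho\,dv_Y$, so
$\int_Z|dt|^2dv<\infty$. Each set $\{j\leq t<j+1\}$ is a fundamental domain
for $\tau$. Hence if $\phi\in C_c^\infty(\R)$ equals 1 on $[0,1]$ and $k$ is
a positive integer, the function $u_k=\phi(t/k)$ lies in $W^{1,2}(\Zt)$ and
satisfies $\|u_k\|^2\geq k\Vol(Z)$ and $\|du_k\|^2\leq C/k$. As $\Zt$ is
complete, this proves the claim.

On the other hand, $0$ is not an eigenvalue, since $\Zt$ is connected and
has infinite volume. So $0$ is not isolated in the spectrum, and the
spectral projection of some compact subinterval of $(0,4)$ is nonzero. A
real function $f\neq0$ in its range lies in the domain of $\Delta^m$, and
$\int f\,q(\Delta)f\,dv<0$ because $q<0$ on $(0,4)$. On a complete manifold
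every power of $\Delta$ is essentially self-adjoint on $C_c^\infty$
(\cite{Ch}). Since $q$ has degree $m$, approximating $f$ in the graph norm
of $\Delta^m$ gives a function in $C_c^\infty(\Zt)$ satisfying the same
strict inequality. By Theorem~\ref{formula}, a multiple of it will serve as
$f_-$. As $\Delta$ is unbounded, its spectrum also meets $(4,\infty)$, and
the same argument gives $f_+$.
\end{proof}

Translating by a power of $\tau$, we may assume that $f_\pm$ are supported
in $\{0<t<k_0\}$ for some integer $k_0\geq2$. Shrinking the cusps, which
amounts to translating $\rho$ and rescaling $g_Y$, we may also assume that
these supports do not meet the cusps.

We next cut off the cusps of $\Zt$ and double the result. Doubling destroys
the hyperbolic metric along a seam, but a seam placed deep in a cusp has
bounded curvature and small volume, as in the collapsing constructions of
\cite{CG}. We will let the depth vary with $t$, so that the total volume of
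the seam stays bounded along an arbitrarily long piece of $\Zt$.

Choose a smooth nondecreasing function $\chi$ on $\R$ with $\chi(u)=u$ for
$u\leq\frac12$ and $\chi(u)=1$ for $u\geq1$. Let $\zeta$ be the function on
$\Zt$ equal to $\chi(2-\rho)$ in the cusps and to 1 elsewhere, and define
$$
N=\{(z,w)\in\Zt\times\R:\ w^2=\zeta(z)\}.
$$
This is a smooth hypersurface, the double of $\{\zeta\geq0\}$. We call the
part where $1\leq\rho\leq2$ the seam. Off the seam, $N$ consists of the two
sheets $w=\pm1$. The set $\{\zeta\geq0\}$ covers a compact core of $Z$. The
fibration of this core lifts to a function $\theta$ with
$\theta\circ\tau=\theta+1$, which is a submersion both on $\{\zeta\geq0\}$
and on its boundary. Pulled back to $N$, it is therefore a proper submersion
with fiber $DF$. We identify $N$ with $DF\times\R$ by the flow of a
$\tau$-invariant vector field $\partial_\theta$ with
$d\theta(\partial_\theta)=1$. Since $N/\tau$ is compact, there is a constant
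$b$ such that $|\theta-t|<b$ on $N$.

Fix a smooth function $\psi\geq0$ on $\R$ with $\psi(t)=0$ for $t\leq0$ and
$\psi(t)=t$ for $t\geq1$. For an integer $K\geq2$, set
$$
\ell(t)=\ell_K(t)=1+K^{-1}\psi(t)\psi(K-t).
$$
Then $\ell=1$ outside $(0,K)$. On $[1,K-1]$ we have $\ell=1+t(K-t)/K$, so
that
$$
1+\tfrac12\min(t,K-t)\leq\ell\leq K,\qquad |\ell'|\leq1,\qquad
\ell''=-2/K .
$$
On $[0,1]$ and $[K-1,K]$, the function $\ell$ and each of its derivatives
are bounded independently of $K$. Consequently
\begin{equation}\label{ell}
|\ell^{(j)}|\leq C_j\,\ell^{1-j}\quad(j\geq1),\qquad\quad
\int_{-2b}^{K+2b}\ell^{-4}\,dt\leq C,
\end{equation}
with constants independent of $K$. Choose a smooth nondecreasing function
$\beta$ with $\beta(\rho)=0$ for $\rho\leq0$ and $\beta(\rho)=1$ for
$\rho\geq1$. Let $\Psi_K$ be the diffeomorphism of $\Zt$ which is the
identity outside the cusps, and in the cusps preserves the $Y$ coordinates
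and sends $\rho$ to $\rho+\beta(\rho)\log\ell_K(t)$. Define metrics on $N$
by
$$
\gamma=(g_Z+dw^2)|_N,\qquad\quad \gamma_K=(\Psi_K^*g_Z+dw^2)|_N .
$$
The metric $\gamma$ is $\tau$-invariant, and $\gamma_K=\gamma$ near every
point where $\theta\leq-b$ or $\theta\geq K+b$. Off the seam $\gamma_K$ is
hyperbolic, and outside the cusps it equals $g_Z$.

\begin{lemma}\label{seam}
The curvature tensor of $\gamma_K$ and each of its covariant derivatives are
bounded independently of $K$. So is the $\gamma_K$-volume of the part of the
seam where $-b\leq\theta\leq K+b$.
\end{lemma}
\begin{proof}
Only the seam needs to be considered. Parametrize the plane curve
$\{w^2=\chi(2-\rho),\ 1\leq\rho\leq2\}$ by arclength as
$(\rho(\sigma),w(\sigma))$, with $\sigma$ in a compact interval. On the
seam,
$$
\gamma_K=e^{-2\rho(\sigma)}\ell(t)^{-2}g_Y
+\big(\rho'(\sigma)\,d\sigma+d\log\ell(t)\big)^2+w'(\sigma)^2d\sigma^2 .
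$$
Take flat coordinates $x$ on $Y$ centered at a given point, let $t_0$ be the
value of $t$ there, and put $x=\ell(t_0)\xi$ and
$\mu(\xi)=\ell(t)/\ell(t_0)$. Then
\begin{equation}\label{rescaled}
\gamma_K=e^{-2\rho}\mu^{-2}|d\xi|^2+(\rho'\,d\sigma+d\log\mu)^2
+w'^2d\sigma^2 .
\end{equation}
We have $\mu(0)=1$. Since $t$ is affine in $x$ with bounded gradient,
\eqref{ell} shows that each derivative of $\mu$ at $\xi=0$ is bounded
independently of $K$ and of the point. The same is therefore true of the
coefficients of \eqref{rescaled}. Because $\rho'^2+w'^2=1$, the form
\eqref{rescaled} at $\xi=0$ is positive definite for every value of $\sigma$
and of $d\mu(0)$. These range over a fixed compact set, so it is uniformly
positive definite. This gives the curvature bounds.

It also shows that the volume element of $\gamma_K$ on the seam is at most
$C\ell(t)^{-4}dv_Y\,d\sigma$. As $dt$ is parallel and nowhere zero, $t$
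pushes the lift of $dv_Y$ forward to $\Vol(Y)\,dt$. On the region in
question $-2b\leq t\leq K+2b$, so the volume bound follows from
\eqref{ell}.
\end{proof}

We now place this geometry inside $M$. Fix a metric $g_D$ on $DF$, and fix
two metrics $\gamma^\pm$ on $N=DF\times\R$ such that
\[
\begin{split}
\gamma^-&=\gamma\ \text{ for }\theta\geq-b-1,\qquad
\gamma^-=g_D+d\theta^2\ \text{ for }\theta\leq-b-2,\\
\gamma^+&=\gamma\ \text{ for }\theta\leq b+1,\qquad\ \ \,
\gamma^+=g_D+d\theta^2\ \text{ for }\theta\geq b+2.
\end{split}
\]
Give $N_K=\{-b-3\leq\theta\leq K+b+3\}$ the metric which equals $\gamma^-$
for $\theta\leq-b$, equals $\gamma_K$ for $-b\leq\theta\leq K+b$, and equals
$(\tau^{-K})^*\gamma^+$ for $\theta\geq K+b$. Since $\tau$ preserves
$\gamma$ and $\partial_\theta$, this metric is smooth and is a product near
both ends. The metric on $DF$ at the left end is $g_D$. At the right end it
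is the image of $g_D$ under the $K$-th power of the monodromy, over which we
have no control. To eliminate that end, we double $N_K$ along it. The result
is a smooth Riemannian manifold $X_K$, identified with the product of $DF$
and an interval, whose metric is $g_D+d\theta^2$ near both ends.

Fix a metric on $M$ which equals $g_D+g_S+d\theta^2$ on a collar
$\Sigma\times(-1,1)$. Cut $M$ along $\Sigma\times\{0\}$ and insert the
Riemannian product $X_K\times\Sb^{n-5}$. As a smooth manifold this is
$\Sigma$ times an interval, attached by the identity at each end, so the
result is again $M$. We denote the resulting metric by $g_K$.

Let $R_K\subset M$ be the union of the original part of $M$ and of the
following subsets of the two copies of $N_K\times\Sb^{n-5}$: the end regions
$\theta\leq-b$ and $\theta\geq K+b$, and the seam between them. The original
part and the end regions are isometric to compact Riemannian manifolds which
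do not depend on $K$. Together with Lemma~\ref{seam}, this shows:
\begin{itemize}
\item The volume of $R_K$ is bounded independently of $K$, as are the
curvature of $g_K$ and each of its covariant derivatives.
\item On $M\setminus R_K$, the metric $g_K$ is locally isometric to the
product $\Hb^5\times\Sb^{n-5}$.
\end{itemize}
Let $\cI$ be any conformally invariant integral, and let $\cT$ and $p>2$ be
as in Theorem~\ref{main}. Both $I(g_K)$ and $\cT(g_K)$ vanish outside $R_K$,
the former by Lemma~\ref{zero}. Hence, as $K\rightarrow\infty$,
\begin{equation}\label{base}
\cI(g_K)=O(1),\qquad\quad\int_M|\cT(g_K)|^p\,dv_{g_K}=O(1).
\end{equation}

It remains to perturb. Take $K=Jk_0$. The $J$ functions
$f_\pm\circ\tau^{-jk_0}$, $0\leq j<J$, have disjoint supports, which lie
outside the cusps and in $\{0<t<K\}$. We regard them as functions on the
sheet $w=1$ of the first copy of $N_K$. Over their supports $g_K=g_Z+g_S$,
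so
$$
h_J^\pm=\sum_{j=0}^{J-1}(f_\pm\circ\tau^{-jk_0})\,g_Z
$$
extends by zero to a smooth symmetric 2-tensor on $M$. For $|s|\leq\log J$,
define
$$
g_{J,s}=g_{Jk_0}+\ep\,h_J^\pm,\qquad\quad\ep=|s|J^{-1/2},
$$
where $\pm$ is the sign of $s$. There is $J_0$ such that these tensors are
positive definite for all $J\geq J_0$. We set
$$
\cG=\{g_{J,s}:\ J\geq J_0,\ |s|\leq\log J\}.
$$

The $J$ perturbed regions are isometric to one another, and their geometry
depends only on $\ep$ and the sign. By \eqref{taylor} and Lemma~\ref{test},
each of them changes $\cI$ by $\pm a(\cI)\ep^2+O(\ep^3)$. Since
$J\ep^3\leq J^{-1/2}(\log J)^3$ is bounded, \eqref{base} gives
\begin{equation}\label{value}
\cI(g_{J,s})=a(\cI)\,s|s|+O(1),
\end{equation}
uniformly on $\cG$. Since $\cT(g_0)=0$, we have $|\cT|=O(\ep)$ on each
perturbed region. Thus \eqref{base} also gives
$$
\int_M|\cT(g_{J,s})|^p\,dv\leq C+CJ\ep^p\leq C+CJ^{1-p/2}(\log J)^p,
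$$
which is bounded because $p>2$. This applies in particular to $\cT=W$ and
$p=n/2$, and proves (2).

For fixed $J$, the left hand side of \eqref{value} is continuous in
$s\in[-\log J,\log J]$. If $a(\cI)\neq0$, it follows from the intermediate
value theorem that its range contains any given real number once $J$ is
large. By Lemma~\ref{symbol} this applies to $\int Q\,dv$, which proves (1).

\section{Proof of Theorem~\ref{general}}\label{last}
The set $\cG$ was constructed without reference to $\cI$, and the last
paragraph of \S 3 shows that $\cI$ takes every real value on $\cG$ whenever
$a(\cI)\neq0$. The Weyl energy is bounded on $\cG$, hence so is any
continuous function of it. This proves (1).

Suppose now that $\cI$ is bounded on one side on the metrics of $M$. By (1)
we have $a(\cI)=0$, so $E'_\delta=0$. For a compactly supported symmetric
2-tensor $h$ on $\R^n$, we may therefore write
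$$
G(\ep)=\int_{\R^n}I(\delta+\ep h)\,dv_{\delta+\ep h}=c(h)\ep^3+O(\ep^4),
$$
where $c$ is a cubic form. If $c(h)\neq0$, then $G$ takes both signs for
small $\ep$. Choose a metric on $M$ which is Euclidean on some ball, and
insert in this ball $J$ disjoint homothetic copies of the perturbation
$\ep h$. By scale invariance this changes $\cI$ by $JG(\ep)$, so $\cI$ is
unbounded in both directions. We conclude that $c=0$, which is the vanishing
of the third variation.

Since $E(\delta)=0$ and $E'_\delta=0$, the polarization of $c$ evaluated on
$(h,h,k)$ is a nonzero constant multiple of
$\int\langle\partial_\ep^2E(\delta+\ep h)|_{\ep=0},k\rangle\,dv_\delta$.
As $k$ is arbitrary and $E$ is local, it follows that
\begin{equation}\label{third}
E(\delta+\ep h)=O(\ep^3)
\end{equation}
at each point, for every germ $h$.

Finally let $n=6$. Write an arbitrary metric in normal coordinates as
$g=\delta+h$, so that $h$ and its first derivatives vanish at the origin.
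The value of $E(\delta+\ep h)$ there is a polynomial in the derivatives of
$\ep h$ of order at least 2, and the orders in each monomial add up to 6. By
\eqref{third}, its linear and quadratic parts vanish. What remains is cubic
in the second derivatives, so $E(g)$ is a homogeneous cubic polynomial in
the curvature tensor. Lovelock's theorem (\cite{L}) states that a
divergence-free natural symmetric 2-tensor which depends on at most two
derivatives of the metric is a linear combination of the Lovelock tensors,
which are homogeneous in curvature of degrees less than $n/2$. Therefore
$E=0$. Since the space of metrics is convex, $\cI$ is constant.

\end{document}
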